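\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{pg}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cO}{\mathscr O}
\newcommand{\cH}{\mathscr H}
\newcommand{\cK}{\mathscr K}
\newcommand{\cM}{\mathscr M}
\newcommand{\cU}{\mathscr U}
\newcommand{\cV}{\mathscr V}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Om}{\widetilde\Omega}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Fil}{Fil}
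\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Torsion and non-degeneration over the integers]{Torsion and non-degeneration for smooth projective schemes over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth projective schemes over $\Z$ whose Hodge and de Rham cohomology contain torsion of any prescribed order. In particular their Hodge numbers jump at any prescribed prime. For every odd prime $p$ we obtain a smooth projective $\Z$-scheme whose Hodge--de Rham spectral sequence modulo $p$ does not degenerate. The same argument proves non-degeneration for Kuga--Sato varieties and for the stacks $\overline{\cM}_{1,n}$ of large dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Good reduction at every prime is a severe restriction on a variety over $\Q$. If $X$ is smooth and proper over $\Z$, then Fontaine \cite{Fontaine} and Abrashkin \cite{Abrashkin} showed that $H^i(X_\Q,\Omega^j)=0$ for $i\neq j$ and $i+j\leq 3$, and Schr\"oer \cite{Schroer} showed that $X_\Q$ cannot be an Enriques surface. The familiar examples, such as flag varieties and toric varieties, have the same Hodge theory in every characteristic. We ask whether this is forced:
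\begin{enumerate}
\item[(i)] At which primes can the Hodge numbers of a smooth projective $\Z$-scheme jump, and what orders of torsion can occur in its Hodge and de Rham cohomology?
\item[(ii)] Must the Hodge--de Rham spectral sequence of each fiber degenerate at $E_1$?
\end{enumerate}

Deligne and Illusie \cite{DI} proved degeneration for smooth proper varieties in characteristic $p$ which lift modulo $p^2$ and have dimension at most $p$, and they asked what happens in higher dimension. Question (ii) is their question under the strongest possible lifting hypothesis. Petrov \cite{Petrov} found non-degenerate examples of dimension $p+1$ which lift to the Witt vectors. His construction, like the Godeaux--Serre examples of jumping Hodge numbers, passes from a quotient stack to a variety by taking a general complete intersection. This preserves good reduction at one chosen prime but gives no control at all the others, so it does not address (i) or (ii).

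\subsection{Schemes over $\Z$}
Our main result is the following.

\begin{thm}\label{T:main}
There are smooth projective $\Z$-schemes $X_n$, $n\geq1$, with geometrically connected fibers of dimension $n+5$, such that the following hold for every prime $p$ and every power $m>1$ of $p$.
\begin{enumerate}
\item[(i)] If $n\geq 2m+10$, then $H^m(X_n,\Omega^{m+11}_{X_n/\Z})$ has an element of order $m/\gcd(m,48)$.
\item[(ii)] If $n\geq 24mp$, then $H^*_{\dR}(X_n/\Z)$ has an element of order $m/\gcd(m,48)$.
\item[(iii)] If $p\geq5$ and $n\geq 2p+10$, or if $p=3$ and $n$ is sufficiently large, then the Hodge--de Rham spectral sequence of $X_n\otimes\F_p$ does not degenerate at $E_1$.
\end{enumerate}
\end{thm}

Applying this at each prime, and using universal coefficients, we get the answer to the first question.

\begin{cor}
Let $a\geq1$ be an integer. For $n$ sufficiently large, both $\bigoplus_{i,j}H^i(X_n,\Omega^j_{X_n/\Z})$ and $H^*_{\dR}(X_n/\Z)$ contain an element of order $a$. In particular, for every $p\mid a$, some Hodge number and some de Rham Betti number of $X_n\otimes\F_p$ is larger than that of $X_n\otimes\Q$.
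\end{cor}

\begin{rem}
By \cite{DI}, an example as in \ref{T:main} (iii) has dimension greater than $p$. For $p\geq 5$ ours has dimension $2p+15$. We do not settle the second question at $p=2$, and we make no claim about torsion in singular cohomology.
\end{rem}

\subsection{Kuga--Sato varieties and pointed curves}
The non-degeneration is already present on some classical spaces. Recall that for $N\geq3$ the \emph{Kuga--Sato variety} of level $N$ and dimension $n+1$ is Deligne's smooth projective compactification, over $\Z[1/N]$, of the $n$-th fiber power of the universal elliptic curve with full level $N$ structure \cite{Deligne,Scholl}.

\begin{thm}\label{T:classical}
Let $p$ be any prime and let $n\geq 2p+10$. The Hodge--de Rham spectral sequence does not degenerate at $E_1$ for the reduction modulo $p$ of
\begin{enumerate}
\item[(i)] the Kuga--Sato variety of dimension $n+1$ and level $N\geq 3$ prime to $p$;
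\item[(ii)] the stack $\overline{\cM}_{1,n+1}$ of stable pointed curves of genus one.
\end{enumerate}
\end{thm}

\subsection{The method}
The scheme $X_n$ compactifies the $n$-th fiber power of the universal curve over $\cM_{1,5}$. Stable curves cannot be used for this, since they have automorphisms. In Section \ref{S:model} we use instead the genus one curves studied by Smyth \cite{Smyth}, whose moduli were described over $\Z$ by Lekili and Polishchuk \cite{LP}. The resulting spaces are singular, but their singularities are cones and can be resolved at all primes at once.

In Section \ref{S:classes} we use the discriminant $\Delta$ to make cohomology classes modulo $m$ on fiber powers of elliptic curves, and we find obstructions to lifting them. In Section \ref{S:proofs} we move these classes to $X_n$. The trace map needed for that step is constructed in the appendix.

\begin{rem}
Fiber powers and Kodaira--Spencer classes also appear in \cite{Petrov}, where they give examples with non-semisimple Sen operator. The integral de Rham cohomology of modular curves with coefficients in symmetric powers was studied by Scholl \cite{SchollASD}, and our use of a K\"unneth projector follows \cite{Deligne,Scholl}. The trace in the appendix is a version of the action of correspondences on Hodge cohomology, for which see Chatzistamatiou--R\"ulling \cite{CR}.
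\end{rem}

\subsection{Conventions}
If $E$ is a curve over $T$, then $E^n_T$ is its $n$-th fiber power over $T$. Differential forms are relative to the ground ring unless another base is indicated. Cohomology of a complex means hypercohomology, and $\mathscr F/m$ means $\mathscr F/m\mathscr F$.

\section{Compactifying fiber powers over $\Z$}\label{S:model}

In this section we construct the schemes $X_n$.

\subsection{Curves of genus one}\label{SS:curves}
By a \emph{genus one curve} over a scheme $T$ we mean a flat proper morphism $C\to T$ of finite presentation whose geometric fibers are reduced connected Gorenstein curves with trivial dualizing sheaf. Let $\cU_n$ be the stack of genus one curves with $n$ sections $p_1,\dots,p_n$ of the smooth locus such that $p_1+\dots+p_n$ is relatively ample. The sections are allowed to meet.

This is an open substack of the algebraic stack of all pointed curves. Indeed, on a reduced connected curve of arithmetic genus one with a marked smooth point on every component, the dualizing sheaf is trivial if and only if $H^1(\cO(p_i))=0$ for all $i$.

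Over an algebraically closed field, a genus one curve is smooth, or is a nodal cycle of rational curves, or has a single singular point which is an \emph{elliptic $l$-fold point} for some $l\geq1$ \cite[Lemma 3.3 and Appendix A]{Smyth}. In the last case the normalization consists of $l$ copies of $\mathbf P^1$. In suitable coordinates $t_1,\dots,t_l$ the local ring at the singular point is defined by
\begin{equation}\label{E:lfold}
f_1(0)=\dots=f_l(0),\qquad f_1'(0)+\dots+f_l'(0)=0.
\end{equation}
We then say that the curve has \emph{type} $l$. Smooth and nodal curves have type $0$. A curve has type at most $4$ if and only if all its points have embedding dimension at most $3$, and it is then a local complete intersection.

\begin{defn}
Let $(C,p_1,\dots,p_{n+1})$ be an object of $\cU_{n+1}$. A \emph{contraction} of it is a morphism $c:C\to\overline C$ to an object $(\overline C,\bar p_1,\dots,\bar p_n)$ of $\cU_n$ such that $c_*\cO_C=\cO_{\overline C}$ after any base change, and $c^{-1}(\bar p_i)=p_i$ as subschemes for $i\leq n$.
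\end{defn}

A contraction is unique if it exists, because $\overline C$ is the Proj of the section ring of $p_1+\dots+p_n$. It is an isomorphism over the complement of $c(p_{n+1})$, and it is an isomorphism everywhere if $p_1+\dots+p_n$ is ample.

Let $U_l$ classify objects of $\cU_l$ with disjoint sections, together with a trivialization of the dualizing sheaf. The group $\Gm$ acts by rescaling the trivialization.

\begin{thm}[{Lekili--Polishchuk \cite[\S\S1.1--1.4]{LP}}]\label{T:LP}
For $l\geq3$ the stack $U_l$ is an affine scheme of finite type over $\Z$. Objects of $U_{l+1}$ admit contractions, and sending an object to its contraction together with the point $c(p_{l+1})$ identifies $U_{l+1}$ with the complement of the marked sections in the universal curve over $U_l$. For $l\geq5$ the graded ring $\cO(U_l)$ is generated over $\Z$ by elements of degree one.
\end{thm}

For $l\geq5$ the scheme $U_l$ is therefore a cone. Its vertex $0\simeq\mathrm{Spec}(\Z)$ is the fixed locus of $\Gm$, and the projective scheme
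\[
\Proj\cO(U_l)=(U_l\setminus 0)/\Gm
\]
is an open substack of $\cU_l$.

\subsection{A projective model}
For $n\geq5$ let $\cU_n'\subset\cU_n$ be the open substack where $p_1,\dots,p_5$ are disjoint.

\begin{lem}\label{L:tower}
Contraction identifies $\cU'_{n+1}$ with the universal curve over $\cU'_n$.
\end{lem}

\begin{proof}
We may work near a geometric point $t$ of the base. Choose a set $J$ with $\{1,\dots,5\}\subset J\subset\{1,\dots,n\}$ which contains one index for each of the distinct points among the first $n$ marked points of the fiber at $t$. Near $t$ the sections indexed by $J$ are disjoint.

We first show that an object of $\cU'_{n+1}$ has a contraction. If $p_{n+1}(t)=p_i(t)$ for some $i\leq n$, then $p_1+\dots+p_n$ is ample near $t$ and we take the identity. Otherwise we apply \ref{T:LP} to the sections indexed by $J\cup\{n+1\}$. The resulting morphism is an isomorphism near the points $p_j(t)$, $j\in J$, so near $t$ it is also a contraction for the full set of sections.

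Conversely, let $\overline C$ be an object of $\cU_n'$ and let $x$ be a section of $\overline C$. We must show that $(\overline C,x)$ comes from an object of $\cU'_{n+1}$ which is unique up to unique isomorphism. If $x(t)=\bar p_i(t)$ for some $i$, then any such object has $p_{n+1}(t)=p_i(t)$, so the only possibility is $(\overline C,\bar p_1,\dots,\bar p_n,x)$. Otherwise \ref{T:LP} gives existence and uniqueness for the sections indexed by $J$. The remaining sections are disjoint from $x$ near $t$, so they lift uniquely.
\end{proof}

Set $P_5=\Proj\cO(U_5)\subset\cU_5'$, and let $P_n$ be its preimage in $\cU'_n$. By \ref{L:tower}, $P_n$ is a projective $\Z$-scheme. The locus of smooth curves in $P_5$ is the scheme $\cM_{1,5}$. If $E$ denotes its universal curve, with origin $p_1$, then the preimage of $\cM_{1,5}$ in $P_{n+5}$ is $E^n_{\cM_{1,5}}$.

\subsection{Resolution}
Call a genus one curve over a scheme $T$ of finite type over $\Z$ \emph{versal} if it comes from a smooth morphism $T\to\cU_n$ for some $n$. The curves over $P_n$, $U_l$ and $\Proj\cO(U_l)$ are versal. The type of a point of $T$ is that of the corresponding geometric fiber.

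\begin{lem}\label{L:local}
Suppose $T$ carries a versal curve, and let $l\geq5$.
\begin{enumerate}
\item[(i)] The points of type at most $4$ form an open subscheme which is smooth over $\Z$.
\item[(ii)] A point of type $l$ has an open neighborhood $T_0$ with a $\Gm$-torsor $T_1\to T_0$ and a smooth morphism $T_1\to U_l$ compatible with the curves.
\item[(iii)] Every point of $U_l$ has type at most $l$, with equality exactly along the vertex.
\end{enumerate}
\end{lem}

\begin{proof}
Embedding dimension is upper semicontinuous, and a reduced proper local complete intersection curve with marked smooth points is unobstructed. This gives (i).

For (ii), choose one marked point on each of the $l$ components. On the open substack of $\cU_n$ where these sections are disjoint and have ample sum, forgetting the other sections defines a morphism to $[U_l/\Gm]$. It is a fiber power of the smooth locus of the universal curve, and so is smooth.

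For (iii), note that a curve in $U_l$ has at most $l$ components. If it has type $l$, choose the coordinates in \eqref{E:lfold} so that the marked points are at infinity. Scaling all the $t_i$ together acts on the pointed curve and rescales the generator $(dt_i/t_i^2)_i$ of the dualizing sheaf with weight $\pm1$. The point of $U_l$ is therefore fixed by $\Gm$, so it lies on the vertex. Such a curve exists over every field, so all points of the vertex have type $l$.
\end{proof}

\begin{pg}\label{P:blowup}
By \ref{L:local}, for $l\geq5$ the points of type at least $l$ form a closed subset of $T$. Let $Z_l\subset T$ be the reduced locally closed subscheme of points of type $l$. Define $\widetilde T\to T$ by blowing up, for each $l\geq5$ in decreasing order, the closure of $Z_l$ in the scheme constructed so far. This makes sense because the earlier blowups are isomorphisms over the points of type at most $l$.

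The construction depends only on the curve, and not on the sections. It commutes with smooth base change, since reduced structures, closures and blowups do.
\end{pg}

\begin{prop}\label{P:smooth}
If $T$ carries a versal curve, then $\widetilde T$ is smooth over $\Z$.
\end{prop}

\begin{proof}
We use induction on the largest type $l$ that occurs. The case $l\leq4$ is \ref{L:local} (i). For $l\geq5$, the inductive hypothesis and \ref{L:local} (ii) reduce us to $T=U_l$.

By \ref{L:local} (iii) the first center is the vertex. Since $\cO(U_l)$ is generated in degree one, its blowup is the total space $V$ of a line bundle over $P=\Proj\cO(U_l)$, and $U_l\setminus0$ is the complement of the zero section. For $j<l$ the stratum $Z_j$ of $U_l$ is the preimage in $U_l\setminus 0$ of the corresponding stratum of $P$. As $U_l\setminus0$ is dense in each fiber of $V\to P$, every later center is the preimage of the corresponding center for $P$. Hence $\widetilde U_l=V\times_P\widetilde P$. All types on $P$ are less than $l$, so $\widetilde P$ is smooth by induction.
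\end{proof}

\begin{defn}\label{D:Xn}
Let $X_n$ be the connected component of $\widetilde P_{n+5}$ which contains the open subscheme $E^n_{\cM_{1,5}}$.
\end{defn}

The scheme $X_n$ is smooth and projective over $\Z$ of relative dimension $n+5$. Its generic fiber is geometrically irreducible, so all its fibers are geometrically connected.

\section{Cohomology classes from cusp forms}\label{S:classes}

From now on we fix a prime $p$ and a power $m>1$ of $p$. We work over the ring of Witt vectors $R=W(\F)$, where $\F$ is an algebraic closure of $\F_p$.

\subsection{Tensor powers of the Gauss--Manin connection}\label{SS:tensor}
Let $E$ be an elliptic curve over a smooth $R$-scheme $T$, and let $\cH=H^1_{\dR}(E/T)$ with its connection $\nabla$. This bundle is an extension of $\omega^{-1}$ by the Hodge bundle $\omega$, and cup product identifies it with its dual. Write $\kappa:\omega\to\omega^{-1}\otimes\Omega^1_T$ for the Kodaira--Spencer map.

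The bundle $\cH^{\otimes k}$ is a K\"unneth summand of $H^k_{\dR}(E^k_T/T)$, compatibly with the connection and the Hodge filtration. Let $M_i$ be the free abelian group on the $i$-element subsets of $\{1,\dots,k\}$. Then
\[
\mathrm{gr}^{k-i}\,\cH^{\otimes k}=\omega^{k-2i}\otimes M_i .
\]
By the Leibniz rule, the map $\theta$ induced by $\nabla$ on the graded pieces is $\kappa\otimes\lambda$, where
\[
\lambda:M_i\to M_{i+1},\qquad \lambda[I]=\sum_{r\notin I}[I\cup\{r\}].
\]
If $\sigma_i\in M_i$ is the sum of all the basis elements, then
\begin{equation}\label{E:sigma}
\lambda\sigma_i=(i+1)\sigma_{i+1}.
\end{equation}
So $\sigma_{m-1}$ lies in the kernel of $\lambda$ modulo $m$. This is the source of the extra Hodge classes.

\begin{pg}\label{P:cases}
It is convenient to treat two cases together. We let $(\cK,\cV,\partial)$ stand for one of
\[
(\Omega^\bullet,\ \cH^{\otimes k},\ \nabla),\qquad\quad (\Omega^{k-i}[i-k],\ \omega^{k-2i}\otimes M_i,\ \theta),
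\]
which we call the \emph{de Rham case} and the \emph{Hodge case}. In the Hodge case $H^k(\cK)=H^i(\Omega^{k-i})$.

Let $n\geq k$ and $\gamma\in H^k(E^n_T,\cK)$. Restrict $\gamma$ to $E^k_T\times\{0\}$, pass to forms relative to $T$, and project to the K\"unneth summand. The result is a section
\[
\langle\gamma\rangle\in H^0(T,\cV),
\]
which we call the \emph{fiber part} of $\gamma$. The same definition applies modulo $m$. Up to sign, $\partial$ is the connecting map for the filtration of $\cK$ by the number of differentials coming from $T$ (see \cite{KO} and \cite[1.4]{Katz72}). Hence $\partial\langle\gamma\rangle=0$.
\end{pg}

\subsection{Obstructions}
The next two lemmas restrict the sections that can be killed by $\partial$.

\begin{lem}\label{L:char0}
Assume that $T\to\cM_{1,1,R}$ is smooth.
\begin{enumerate}
\item[(i)] If $2i<k$, then $\theta$ is injective on $\omega^{k-2i}\otimes M_i$.
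\item[(ii)] Let $u$ be a horizontal section of $\Hom(\cH^{\otimes a'},\cH^{\otimes a})$, where $a\neq a'$. Let $b\in T(R)$ and let $x,y$ be a basis of $\cH_b$. Then the coefficient of $x^{\otimes a}$ in $u(x^{\otimes a'})$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\kappa$ is injective by the smoothness assumption. Over $\Q$, the map $\lambda$ is the lowering operator of $\mathfrak{sl}_2$ on the subspace of weight $k-2i$ in $(\Q^2)^{\otimes k}$, and it is injective when this weight is positive. Since $T$ is flat over $\Z$, we get (i).

For (ii), embed $R$ in $\mathbf C$. Each component of $T_{\mathbf C}$ dominates $\cM_{1,1}$, so its monodromy group is Zariski dense in $\mathrm{SL}_2$. The value of $u$ at $b$ is therefore $\mathrm{SL}(\cH_b)$-equivariant. But $x^{\otimes a}$ and $x^{\otimes a'}$ have different weights for the diagonal torus.
\end{proof}

Let $L$ be a finite separable extension of $\F((q))$. Then $\Omega^1_{L/\F}=L\,dq$. The derivation $D=q\,d/dq$ of $L$ satisfies $D^p=D$, as both sides are derivations sending $q$ to $q$. For the Tate curve over $L$, the space $\cH$ has a basis $x,y$, with $x$ the canonical differential, such that $\nabla_Dx=y$ and $\nabla_Dy=0$ \cite[A1.3]{Katz73}. We use $x$ to trivialize $\omega$.

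\begin{lem}\label{L:Tate}
For the Tate curve over $L$, let $u\in\Fil^{k-p+1}\cH^{\otimes k}$ be horizontal, with graded class $g\sigma_{p-1}$ for some $g\in L$. Then $Dg=0$.
\end{lem}

\begin{proof}
The basis $x,y$ identifies $\cH^{\otimes k}$ with $\bigoplus_iL\otimes M_i$, and $\nabla_D$ with $D+\lambda$. Write $u=u_0+\dots+u_{p-1}$ accordingly, so that $u_{p-1}=g\sigma_{p-1}$. We have $Du_0=0$ and $Du_i=-\lambda u_{i-1}$. Since $D$ commutes with $\lambda$, induction gives $D^{i+1}u_i=0$. Thus $Du_{p-1}=D^pu_{p-1}=0$.
\end{proof}

\subsection{Extension across the cusps}\label{SS:cusps}
Let $S$ be either the compactified modular curve over $R$ of full level $N\geq3$ prime to $p$, or the stack $\overline{\cM}_{1,1,R}$. Let $\infty\subset S$ be the divisor of cusps, let $S^\circ$ be its complement, and let $\overline E\to S$ be the universal semistable curve \cite{DR}. The total space $\overline E$ is smooth over $R$. Near a node it is given \'etale locally by $vw=t$, where $t$ is an equation of $\infty$.

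Give $S$ and $\overline E$ the log structures defined by $\infty$ and its preimage. Let $f:Y\to S$ be the $k$-th fiber power of $\overline E$. It is singular, but it is log smooth, and there is an exact sequence of vector bundles
\begin{equation}\label{E:log}
0\to f^*\Omega^1_S(\infty)\to\Omega^1_Y(\log)\to\Omega^1_{Y/S}(\log)\to0.
\end{equation}
The relative log Hodge and de Rham cohomology sheaves of $\overline E$ are locally free. In particular $\cH$ extends to $S$ as an extension of $\omega^{-1}$ by $\omega$, and it remains self-dual. The relative log cohomology of $Y$ is given by the K\"unneth formula, also modulo $m$. Thus $\cV$ is defined on all of $S$.

Let $\cK_Y$ be the logarithmic version of $\cK$ on $Y$, multiplied by the ideal of $f^{-1}(\infty)$. In the de Rham case this is a complex because $dt=t\,d\log t$.

\begin{prop}\label{P:lift}
Let $s\in H^0(S,\cV(-\infty)/m)$ be a section with $\partial s=0$ on $S^\circ$. Then there is a class in $H^k(Y,\cK_Y/m)$ whose fiber part over $S^\circ$ is $s$.
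\end{prop}

\begin{proof}
Let $\cK'$ be $\Omega^\bullet$ in the de Rham case and $\Omega^{k-i-1}[i+1-k]$ in the Hodge case. A subscript $Y/S$ will denote the relative logarithmic version. From \eqref{E:log} we get an exact sequence
\[
0\to\Omega^1_S\otimes\cK'_{Y/S}[-1]\to\cK_Y\to\cK_{Y/S}(-\infty)\to0,
\]
which stays exact modulo $m$.

Let $z_r:Y\to Y$ replace the $r$-th coordinate by zero. The $z_r$ are commuting idempotent morphisms of log schemes, or log stacks, over $S$. So
\[
e=(1-z_1^*)\cdots(1-z_k^*)
\]
is an idempotent acting on the long exact cohomology sequence and on the Leray spectral sequences for $f$. It kills every K\"unneth component which has degree zero in some factor, and is the identity on the others. Hence it kills $R^jf_*\cK_{Y/S}$ and $R^jf_*\cK'_{Y/S}$ for $j<k$, and $eR^kf_*\cK_{Y/S}=\cV$. The same is true modulo $m$.

Applying $e$ to the long exact sequence therefore gives an exact sequence
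\[
eH^k(Y,\cK_Y/m)\to H^0(S,\cV(-\infty)/m)\to H^0(S,\Omega^1_S\otimes eR^kf_*\cK'_{Y/S}/m).
\]
Over $S^\circ$ the second map is $\pm\partial$. Its target consists of sections of a vector bundle modulo $m$, and these are determined by their restrictions to $S^\circ$. So $s$ maps to zero.
\end{proof}

If $\Gamma$ is a normal scheme, flat and of finite type over $R$, let $\Om^j_\Gamma$ be the reflexive hull of $\Omega^j_{\Gamma/R}$. Its sections are the rational $j$-forms which come from $\Omega^j_{\Gamma/R}$ at every point of codimension one. These sheaves form a differential graded algebra $\Om^\bullet_\Gamma$. We write $\widetilde\cK_\Gamma$ for the corresponding version of $\cK$.

\begin{lem}\label{L:poles}
Let $h:\Gamma\to Y$ be a morphism sending the generic points of $\Gamma$ into $f^{-1}(S^\circ)$. Then pullback of forms defines a map $h^{-1}\cK_Y\to\widetilde\cK_\Gamma$.
\end{lem}

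\begin{proof}
We must check regularity at a point of codimension one lying over $\infty$, and we may do so \'etale locally. Let $\varpi$ be a uniformizer there. The bundle $\Omega^1_Y(\log)$ is generated by regular forms and by forms $d\log v$, where $v$ is invertible over $S^\circ$. The pullback of $d\log v$ is an integer multiple of $d\varpi/\varpi$ plus a regular form. A wedge product of such forms therefore becomes regular after multiplication by $\varpi$. As $\varpi$ divides $h^*t$, the lemma follows.
\end{proof}

\section{Torsion and non-degeneration}\label{S:proofs}

\subsection{Classes on a smooth compactification}\label{SS:setup}
Consider the following data:
\begin{enumerate}
\item[(a)] an elliptic curve $E$ over an $R$-scheme $B$ such that $B\to\cM_{1,1,R}$ is smooth and surjective;
\item[(b)] a connected smooth proper $R$-scheme $X$ containing $U=E^n_B$ as an open subscheme;
\item[(c)] a finite \'etale cover $B'\to B$ of degree $\nu$, and a full level $N$ structure on $E$ over $B'$, where $N\geq3$ is prime to $p$.
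\end{enumerate}
Let $S$ be the modular curve of level $N$, so that (c) gives a morphism $B'\to S^\circ$. For a section $s$ of $\cV/m$ over $S^\circ$, let $\Tr s\in H^0(B,\cV/m)$ be the trace of its pullback to $B'$. If $s$ comes from $\cM_{1,1}$, then $\Tr s=\nu s$. Every $\F$-point of $B$ lifts to $B(R)$, and in particular $B(R)$ is nonempty.

\begin{prop}\label{P:classes}
Let $k\leq n$ and let $s$ be as in \ref{P:lift}. There is a class $\alpha\in H^k(X,\cK/m)$ whose fiber part agrees with $\Tr s$ at every point $b\in B(R)$.
\end{prop}

\begin{proof}
Let $U'=E^n_{B'}$. It is finite \'etale over $U$, and projection to the first $k$ factors gives a morphism $U'\to Y$. Let $X'$ be the normalization of $X$ in $U'$, and let $\Gamma$ be the normalization of the closure of $U'$ in $X'\times_RY$. We obtain a morphism $h:\Gamma\to Y$ and a proper morphism $\pi:\Gamma\to X$ with $\pi^{-1}(U)=U'$.

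By \ref{L:poles}, the class of \ref{P:lift} pulls back to a class $\gamma\in H^k(\Gamma,\widetilde\cK_\Gamma/m)$. Apply \ref{P:trace} to $\gamma$. It gives a class $\alpha$ on $X$ which has the same restriction as $\Tr_{U'/U}(\gamma|_{U'})$ to each of the smooth proper subschemes $E^n_b\subset U$. The fiber part of this trace is $\Tr s$.
\end{proof}

\begin{prop}\label{P:torsion}
\begin{enumerate}
\item[(i)] If $n\geq2m+10$, then $H^m(X,\Omega^{m+11})$ has a torsion element $\beta$ such that $c\beta=0$ implies $m\mid c\nu$, for $c\in\Z$.
\item[(ii)] If $n\geq24mp$, then the same holds for $H^*_{\dR}(X/R)$.
\end{enumerate}
\end{prop}

\begin{proof}
In each case we choose a section $s$, take the class $\alpha$ of \ref{P:classes}, and let $\beta\in H^{k+1}(X,\cK)$ be its Bockstein. Then $m\beta=0$. If $c\beta=0$, then $c\alpha$ is the reduction of a class in $H^k(X,\cK)$. The fiber part $u\in H^0(B,\cV)$ of that class satisfies
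\begin{equation}\label{E:cong}
\partial u=0,\qquad u(b)\equiv c\,(\Tr s)(b)\pmod m\quad\text{for }b\in B(R).
\end{equation}
Recall that the discriminant $\Delta$ is a section of $\omega^{12}$ which vanishes along $\infty$ and nowhere else.

(i) Take the Hodge case with $i=m-1$ and $k=2m+10$, so that $k-2i=12$ and $k-i=m+11$. Let $s=\Delta\sigma_{m-1}$. By \eqref{E:sigma} we have $\theta s=0$ modulo $m$. By \ref{L:char0} (i), a section $u$ as in \eqref{E:cong} is zero. Hence $c\nu\Delta(b)\equiv0$ modulo $m$, and so $m\mid c\nu$.

(ii) Let $p^r$ be the least power of $p$ greater than $12m$, and set
\[
a=p^r-1,\qquad a'=a-12m,\qquad k=a+a'<24mp.
\]
All the binomial coefficients $\binom aj$, $0\leq j\leq a$, are prime to $p$. The averaging map
\[
\iota:\Sym^a\cH\to\cH^{\otimes a}
\]
sends $x^{a-j}y^j$ to $\binom aj^{-1}$ times the sum of the distinct tensors with these factors. It is therefore defined over $R$. (This is the usual self-duality of the Steinberg module.)

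View $\Delta$ as a section of $\omega^{12}\subset\Sym^{12}\cH$, and let $s$ be the composition
\[
\cH^{\otimes a'}\longrightarrow\Sym^{a'}\cH\xrightarrow{\ \cdot\Delta^m\ }\Sym^a\cH\xrightarrow{\ \iota\ }\cH^{\otimes a}.
\]
By the self-duality of $\cH$, this is a section of $\cH^{\otimes k}(-\infty)$. The first and last maps are horizontal, and $\nabla(\Delta^m)=m\Delta^{m-1}\nabla\Delta$ in the symmetric algebra. So $s$ is horizontal modulo $m$, and we may use it in the de Rham case.

Take $b\in B(R)$ and a basis $x,y$ of $\cH_b$ with $x$ spanning $\omega_b$. Then $s(b)$ sends $x^{\otimes a'}$ to a unit times $x^{\otimes a}$. Comparing \eqref{E:cong} with \ref{L:char0} (ii) gives $m\mid c\nu$.
\end{proof}

\begin{prop}\label{P:nondeg}
Let $g\in H^0(S_\F,\omega^w(-\infty))$ be a cusp form. Assume that $\Tr g$ is the pullback of a modular form $g_0$ on $\cM_{1,1,\F}$ whose $q$-expansion satisfies $Dg_0\neq0$. If $n\geq w+2p-2$, then the Hodge--de Rham spectral sequence of $X_\F$ does not degenerate at $E_1$.
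\end{prop}

\begin{proof}
Take the Hodge case with $m=p$, $i=p-1$ and $k=w+2p-2$, and put $j=k-p+1$. By \eqref{E:sigma} we may apply \ref{P:classes} to $s=g\sigma_{p-1}$. We get $\alpha\in H^{p-1}(X_\F,\Omega^j)$ whose fiber part agrees with $g_0\sigma_{p-1}$ at every closed point of $B_\F$. As $B_\F$ is reduced, $\langle\alpha\rangle=g_0\sigma_{p-1}$.

Suppose that the spectral sequence degenerates. Then $\alpha$ lifts to $H^k(X_\F,\Omega^{\geq j})$. By \ref{SS:setup} (a), the Tate curve comes from a point of $B(L)$ for some finite separable extension $L$ of $\F((q))$. Pull the lift back to $E^k_L$ and take its image in the summand $\cH^{\otimes k}$ of $H^k_{\dR}(E^k_L/L)$. This image is horizontal, because it comes from de Rham cohomology relative to $\F$. It lies in $\Fil^j$ and has graded class $g_0\sigma_{p-1}$. This contradicts \ref{L:Tate}.
\end{proof}

\subsection{Proofs of the main theorems}
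Hodge and de Rham cohomology commute with the flat base change $\Z\to R$, and degeneration is unaffected by extending $\F_p$ to $\F$. We may therefore work over $R$.

\begin{proof}[Proof of \ref{T:main}]
Let $X_n$ be as in \ref{D:Xn}. In \ref{SS:setup} take $X=X_n\otimes R$ and $B=\cM_{1,5,R}$. Let $B'$ be the scheme of full level $N$ structures, where $N=3$ if $p\neq3$ and $N=4$ if $p=3$. Then $\nu=|\mathrm{GL}_2(\Z/N)|$ is $48$ or $96$ respectively, and in both cases it has the same $p$-part as $48$. Statements (i) and (ii) now follow from \ref{P:torsion}, since the cohomology groups of $X_n$ are finitely generated and $p$ is a uniformizer of $R$.

For (iii) with $p\geq5$, apply \ref{P:nondeg} to $g=\Delta$, for which $g_0=48\Delta=48q+\cdots$.

Now let $p=3$. The open substack of $\cM_{1,1,\F}$ where the modular form $c_4$ is invertible has affine coarse space and stabilizers of order $2$. Taking global sections of quasi-coherent sheaves on it is therefore exact. The trace map of the finite \'etale cover $S^\circ_\F\to\cM_{1,1,\F}$ is surjective, so there is a function $\phi$ of trace $1$ on the preimage of this substack. For large integers $a$ and $b$, the product $g=c_4^a\Delta^b\phi$ is a cusp form on $S_\F$, with trace $g_0=c_4^a\Delta^b=q^b+\cdots$. Choose $b$ prime to $3$ and apply \ref{P:nondeg}.
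\end{proof}

\begin{proof}[Proof of \ref{T:classical}]
For (i), let $X$ be a connected component of the Kuga--Sato variety over $R$, and let $B'=B$ be the corresponding component of $S^\circ$. Apply \ref{P:nondeg} with $g=g_0=\Delta$.

For (ii), take $S=\overline{\cM}_{1,1,R}$, $m=p$, $k=2p+10$ and $j=k-p+1$. The forgetful maps to $\overline E=\overline{\cM}_{1,2,R}$ define a morphism $\overline{\cM}_{1,n+1,R}\to Y$. Apply \ref{P:lift} to $\Delta\sigma_{p-1}$, and pull the resulting class back using \ref{L:poles} on \'etale charts. We get a class $\alpha\in H^{p-1}(\overline{\cM}_{1,n+1,\F},\Omega^j)$.

Let $A'$ be the fiber of $\overline{\cM}_{1,n+1}\to\overline{\cM}_{1,1}$ over the Tate curve, with $L=\F((q))$. It is smooth and projective over $L$, and it has a birational morphism $\rho:A'\to A=E^n_L$. The image of $\alpha$ in $H^{p-1}(A',\Omega^j_{A'/L})$ is $\rho^*\gamma$, for a class $\gamma$ on $A$ with fiber part $\Delta\sigma_{p-1}$.

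If the spectral sequence degenerates, then $\rho^*\gamma$ lifts to $H^k(A',\Omega^{\geq j}_{A'/L})$ with horizontal image $u'\in H^k_{\dR}(A'/L)$. The map $\rho^*$ is an isomorphism in degree $2n$. So by Poincar\'e duality there is a unique $u\in H^k_{\dR}(A/L)$ with
\[
\rho^*(u\cdot v)=u'\cdot\rho^*v\qquad\text{for all }v\in H^{2n-k}_{\dR}(A/L),
\]
and $u$ is horizontal. Taking $v\in\Fil^{n-j+1}$ shows that $u\in\Fil^j$. Taking $v\in\Fil^{n-j}$ and using Serre duality shows that the graded class of $u$ is $\gamma$. The component of $u$ in $\cH^{\otimes k}$ now contradicts \ref{L:Tate}.
\end{proof}

\begin{rem}
The proof of \ref{T:main} (iii) fails for $p=2$ because the automorphism $-1$ makes $\Tr g$ vanish modulo $2$. This does not affect \ref{T:classical}, where no level structure has to be removed.
\end{rem}

\appendix
\section{A trace map from a normal source}

The scheme $\Gamma$ used in \ref{P:classes} may be singular, and we cannot appeal to resolution in mixed characteristic. We explain here why duality is enough.

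\begin{pg}
Let $R$, $m$ and $\cK$ be as in Section \ref{S:classes}. Let $X$ be a connected smooth proper $R$-scheme of relative dimension $d$, and let $\pi:\Gamma\to X$ be a proper morphism with $\Gamma$ normal. Let $U\subset X$ be an open subscheme such that $U'=\pi^{-1}(U)$ is dense in $\Gamma$ and finite \'etale over $U$. The trace on forms commutes with the differential, so it defines a map
\[
\Tr:H^k(U',\cK/m)\to H^k(U,\cK/m).
\]
\end{pg}

\begin{prop}\label{P:trace}
For every $\gamma\in H^k(\Gamma,\widetilde\cK_\Gamma/m)$ there is a class $\alpha\in H^k(X,\cK/m)$ with the following property. If $A\subset U$ is a closed subscheme which is smooth and proper over $R$, then $\alpha$ and $\Tr(\gamma|_{U'})$ have the same restriction to $A$.
\end{prop}

\begin{proof}
\emph{Step 1: top forms.} The dualizing complex $\pi^!\Omega^d_X$ has no cohomology in negative degrees, and its cohomology $\omega_\Gamma$ in degree zero is reflexive. On the regular locus of $\Gamma$ the morphism $\pi$ is a local complete intersection. There $\omega_\Gamma$ is the determinant of the cotangent complex of $\Gamma/R$, and it receives a canonical map from $\Omega^d_{\Gamma/R}$. The regular locus contains all points of codimension one, so this map induces a map $\Om^d_\Gamma\to\omega_\Gamma$. By adjunction we obtain
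\[
R\pi_*\Om^d_\Gamma\to\Omega^d_X,
\]
which is the usual trace over $U$. Composing with the trace $\int_X$ of Serre duality gives a map $\int_\Gamma:H^d(\Gamma,\Om^d_\Gamma)\to R$. On classes supported on a closed subset of $\Gamma$ contained in $U'$ we have
\begin{equation}\label{E:int}
\int_\Gamma=\int_X\circ\Tr .
\end{equation}
The same holds modulo $m$, and on the generic fiber.

\emph{Step 2: exact forms.} We claim that $\int_\Gamma d\xi=0$ for $\xi\in H^d(\Gamma,\Om^{d-1}_\Gamma)$. Since $R$ is torsion free, this can be checked on the generic fiber. Choose there a finite set $Z\subset U'$ of closed points meeting every component. The complement of $Z$ has no proper component, so its coherent cohomology vanishes in degree $d$ by Lichtenbaum's theorem. Hence $\xi$ lifts to a class supported on $Z$. By \eqref{E:int} we get $\int_\Gamma d\xi=\int_Xd\Tr\xi=0$.

The fibers of $\Gamma/R$ have dimension $d$. So $H^{2d}(\Gamma,\Om^\bullet_\Gamma/m)$ is the cokernel modulo $m$ of
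\[
d:H^d(\Gamma,\Om_\Gamma^{d-1})\to H^d(\Gamma,\Om^d_\Gamma),
\]
and $\int_\Gamma$ descends to a map $H^{2d}(\Gamma,\Om^\bullet_\Gamma/m)\to R/m$. Formula \eqref{E:int} remains valid, since de Rham classes of degree $2d$ with supports also come from $H^d$ of the top forms.

\emph{Step 3: the class $\alpha$.} Put $\cK^*=\Omega^\bullet$ in the de Rham case, and $\cK^*=\Omega^{d-j}[j-d]$ if $\cK=\Omega^j[-j]$. The ring $R/m$ is self-injective. So Poincar\'e duality \cite[VII.2]{Berthelot}, or Serre duality, gives a perfect pairing between $H^k(X,\cK/m)$ and $H^{2d-k}(X,\cK^*/m)$. Define $\alpha$ by
\[
\int_X\alpha\cdot\xi=\int_\Gamma\gamma\cdot\pi^*\xi\qquad\text{for all }\xi\in H^{2d-k}(X,\cK^*/m).
\]

\emph{Step 4: restriction to $A$.} Let $\delta=\alpha|_U-\Tr(\gamma|_{U'})$. By \eqref{E:int} and the projection formula, $\int_X\delta\cdot\xi=0$ for every $\xi\in H_A^{2d-k}(X,\cK^*/m)$.

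We may assume that $A$ has pure codimension $c$. If $x_1,\dots,x_c$ are local equations of $A$, then multiplication by $dx_1\wedge\dots\wedge dx_c/(x_1\cdots x_c)$ defines the Gysin map
\[
G:\Omega^\bullet_A[-2c]\to R\underline\Gamma_A\Omega^\bullet_X .
\]
It is linear over $\Omega^\bullet_X$, raises the degree of forms by $c$, and is compatible with traces up to sign \cite[VI.3 and VII]{Berthelot}. So for every class $\eta$ on $A$ modulo $m$ of degree complementary to $\delta|_A$, we have
\[
\int_A\delta|_A\cdot\eta=\pm\int_X\delta\cdot G(\eta)=0.
\]
By duality on $A$ we conclude that $\delta|_A=0$.
\end{proof}

\end{document}
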